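\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{thm}{Theorem}
\renewcommand{\thethm}{\Alph{thm}}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\q}{\mathbf q}
\newcommand{\p}{\mathbf p}
\newcommand{\x}{\mathbf x}
\newcommand{\y}{\mathbf y}
\newcommand{\vv}{\mathbf v}
\newcommand{\et}{\boldsymbol\eta}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\RP}{R^{\mathrm{pr}}}

\title{Inhomogeneous Diophantine approximation by primes with a fixed matrix}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For a fixed $n\times m$ matrix $\Theta$, Jarn\'{\i}k's transference theorem tells how well every shift is approximated by the vectors $\Theta\q$ modulo one. We prove a transference theorem for vectors $\q$ with prime coordinates. It holds for all real matrices and all shifts: up to logarithms, the restriction to primes costs at most two columns of the matrix. For typical $\Theta$ this gives the exponent $(m-2)/n$, while no exponent above $m/n$ is possible. The result is deduced from a version of the Green--Tao--Ziegler theorem in which the coefficients of the linear forms are not bounded.
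\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Setup and notation}

Let $\Theta$ be a real matrix with $n$ rows and $m$ columns, and let $\et\in\R^n$ be a shift. We write $|\cdot|$ for the supremum norm and $\|\cdot\|$ for the distance in this norm to the integer lattice. The fixed matrix theory of Moshchevitin and Neckrasov \cite{MN} studies the small values of $\|\Theta\q-\et\|$, $\q\in\Z^m$, as the shift varies. Its statements about \emph{every} shift are bounds for the function
$$
R_\Theta(Q)=\max_{\et\in\R^n}\ \min_{\q\in\Z^m,\ |\q|\le Q}\|\Theta\q-\et\|.
$$
They come from Jarn\'{\i}k's transference theorem (Theorem \ref{thmA} below), whose proof uses the fact that $\q$ runs through a group.

Call $\p=(p_1,\dots,p_m)$ a \emph{prime vector} if all $p_i$ are primes. Our object is the function
$$
\RP_\Theta(N)=\max_{\et\in\R^n}\ \min_{\p\text{ prime},\ |\p|\le N}\|\Theta\p-\et\|.
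$$
Except in Theorem \ref{thmA}, we assume that $m\ge3$. For $i\ne j$, let $\Theta^{ij}$ be the matrix obtained from $\Theta$ by deleting the columns $i$ and $j$, and put
$$
R^*_\Theta(Q)=\max_{i\ne j}R_{\Theta^{ij}}(Q).
$$

\subsection{Selected results}

The first theorem says that $m$ primes approximate essentially as well as $m-2$ integers. It has no Diophantine hypothesis, and its constants do not depend on $\Theta$ or $\et$. A more general version of part (a) is Theorem \ref{lattice}.

\begin{theorem}\label{main}
Let $\Theta$ be any real $n\times m$ matrix.
\begin{enumerate}
\item[(a)] There is $C=C(m,n)$ such that for all $Q\ge3$,
$$
\RP_\Theta\big(Q(\log Q)^C\big)\le(\log Q)^C\,R^*_\Theta(Q).
$$
\item[(b)] Let $0<\varepsilon<1$ and $A\ge1$. If $N$ is a large integer and $N^\varepsilon R^*_\Theta(N^{1-\varepsilon})\le\Delta<\frac12$, then for every $\et\in\R^n$,
$$
\sum_{\substack{\p\text{ prime},\ |\p|\le N\\ \|\Theta\p-\et\|\le\Delta}}\log p_1\cdots\log p_m
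=(2\Delta)^nN^m\Big(1+O_{m,n,\varepsilon,A}\big((\log N)^{-A}\big)\Big).
$$
\end{enumerate}
\end{theorem}

The second theorem shows what this gives for typical and for algebraic matrices.

\begin{theorem}\label{typical}
For almost every real $n\times m$ matrix $\Theta$,
$$
\RP_\Theta(N)\le N^{-\frac{m-2}{n}+o(1)}\qquad(N\to\infty).
$$
The same holds if $n=1$ and $\Theta=(\theta_1,\dots,\theta_m)$, where $1,\theta_1,\dots,\theta_m$ are algebraic and linearly independent over $\mathbb Q$.
\end{theorem}

Comparing volumes gives $\RP_\Theta(N)\gg N^{-m/n}$, so the exponent is asymptotically optimal as $m$ grows. We do not reach $m/n$ itself; Theorem \ref{threshold} shows that Gowers uniformity of the primes alone cannot give more than we obtain. For comparison, suppose that one expands the condition $\|\Theta\p-\et\|\le\Delta$ into about $\Delta^{-n}$ characters and estimates them one at a time. Even square-root cancellation in every sum over primes then gives only the exponent $m/(2n)$. Theorem \ref{typical} passes this barrier for all $m\ge5$.

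Both theorems rest on Theorem \ref{gtz}, an asymptotic formula for prime values of linear forms with coefficients of arbitrary size. Its main hypothesis is that any two of the forms take at least $N^2(\log N)^{-A}$ pairs of values of size at most $N$.

\medskip

The classical transference theory is presented in \cite[Chapter V]{Ca1}. Its metric side was developed by Bugeaud and Laurent \cite{BL}, by Moshchevitin and Neckrasov \cite{MN}, and by Kim and Neckrasov \cite{KN}. Linear inequalities in primes were studied with the circle method by Baker \cite{Ba}, Vaughan \cite{Va} and many others; for three primes, Matom\"aki \cite{Ma} obtained the exponent $2/9$.

Green, Tao and Ziegler \cite{GT,GT2,GTZ} counted prime values of linear forms with bounded coefficients. Bienvenu \cite{Bi} allowed coefficients up to a power of $\log N$. Larger moduli and coefficients were treated on average by Shao and Ter\"av\"ainen \cite{ST} and by Grimmelt and Ter\"av\"ainen \cite{GrT}. The closest predecessor of Theorem \ref{main} is the work of Walker \cite{Wa}, who used Gowers norms to solve systems of linear inequalities in primes. There the coefficients are algebraic and the size of the target is fixed.

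The deep input in our proof is the quantitative Gowers uniformity of the primes, due to Leng \cite{Le} and based on \cite{LSS,TT}. Removing the forms one by one with the Cauchy--Schwarz inequality is the method of \cite{GT}. Our addition is Proposition \ref{vN}. It selects the directions for this method by the pigeonhole principle, so that the coefficients never enter the estimates.

\subsection{Structure of the paper}

{\bf Section \ref{defs}} contains the definitions. The general results are stated in {\bf Section \ref{results}}; known theorems carry letters and new ones carry numbers. {\bf Section \ref{cases}} gives applications, including Theorem \ref{typical}. {\bf Section \ref{lemmata}} collects lemmata on lattice points and sieves. Proposition \ref{vN} is proved in {\bf Section \ref{neumann}}, and the main results in {\bf Section \ref{proofs}}.

\section{Definitions and conventions}\label{defs}

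From now on $N$ is a large integer and $L=\log N$. Implied constants may depend on the dimensions and on the parameters $k$ and $A$. In the general results they never depend on the forms, lattices or convex sets. Some constants are ineffective, because Siegel's theorem is used.

\subsection{Diophantine exponents}

For a real matrix $M$, the exponent $\omega(M)$ is the supremum of the $\gamma$ such that $\|M\y\|\le|\y|^{-\gamma}$ for infinitely many integer vectors $\y$. If $\gamma>\omega(M)$, then $\|M\y\|\gg_{M,\gamma}|\y|^{-\gamma}$ for all integer $\y\ne\mathbf0$.

A row $(\theta_1,\dots,\theta_m)$ is \emph{of Roth type} if every column made of $j$ of its entries has exponent $1/j$. Almost every row is of Roth type. By Schmidt's theorem \cite{Sc}, so is every algebraic row as in Theorem \ref{typical}.

\subsection{Systems of affine forms}

Let $\ell_1,\dots,\ell_m$ be affine forms on $\R^d$ with integer coefficients, and let $\dot\ell_i$ be the linear part of $\ell_i$. Let $B\subset\R^d$ be a compact convex body, symmetric about the origin, and put $B_\Z=B\cap\Z^d$.

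\begin{definition}\label{nondeg}
The forms are \emph{$(N,\rho)$-nondegenerate on $B$} if $|\dot\ell_i|\le N$ on $B_\Z$ for all $i$, and for all $i\ne j$ the map $(\dot\ell_i,\dot\ell_j)$ takes at least $\rho N^2$ different values on $B_\Z$.

A \emph{region} for these data is a convex set $K\subset\R^d$ such that $K-K\subset B$ and $1\le\ell_i\le N$ on $K$ for all $i$.

For $T\ge1$, the body $B$ is \emph{$T$-thick} if $T^{-1}B$ contains $d$ linearly independent integer vectors.
\end{definition}

The \emph{local factor} of the system at a prime $p$ is
$$
\beta_p=\Big(1-\frac1p\Big)^{-m}p^{-d}\,\#\{\x\bmod p:\ p\nmid\ell_1(\x)\cdots\ell_m(\x)\}.
$$
By the Bonferroni inequalities,
\begin{equation}\label{beta}
\beta_p=1+O(p^{-2})\quad\text{if the $\dot\ell_i$ are pairwise linearly independent modulo $p$.}
\end{equation}

\subsection{Redundant lattices}

Here $n\ge0$. Put $G=\Z^m\times\R^n$ and $\Pi(Q,\delta)=[-Q,Q]^m\times[-\delta,\delta]^n$, where $Q\ge1$ and $\delta>0$. Let $\Gamma\subset G$ be a lattice of rank $m+n$.

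\begin{definition}
The lattice $\Gamma$ is \emph{$(Q,\delta)$-redundant} if, for all $1\le i<j\le m$, every coset of $\Gamma$ in $G$ contains a point of $\Pi(Q,\delta)$ whose $i$-th and $j$-th coordinates vanish.

A coset is \emph{admissible} if for every prime $p$ it contains a point whose first $m$ coordinates are all coprime to $p$.
\end{definition}

The basic example is
$$
\Gamma_\Theta=\{(\q,\Theta\q-\mathbf a):\ \q\in\Z^m,\ \mathbf a\in\Z^n\}.
$$
Its cosets are the sets $\{(\q,\Theta\q-\mathbf a-\et)\}$ with $\et\in\R^n$. Hence all of them are admissible, and $\Gamma_\Theta$ is $(Q,R^*_\Theta(Q))$-redundant.

\subsection{Gowers norms and the Cram\'er model}

For a real function $f$ on $\Z$ and $k\ge2$, put
$$
\|f\|_{U^k}^{2^k}=N^{-k-1}\sum_{x,\mathbf h}\ \prod_{\boldsymbol\omega\in\{0,1\}^k}f(x+\boldsymbol\omega\cdot\mathbf h),
$$
where $(x,\mathbf h)\in\Z\times\Z^k$ runs over the cubes with all vertices in $[1,N]$. This is the usual norm $U^k[N]$, up to a bounded factor. If $|f|\le1$ and $f$ is nonzero at no more than $\tau N$ points, then $\|f\|_{U^k}^{2^k}\ll\tau$.

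Let $\Lambda(x)=\log x$ for prime $x$, and $\Lambda(x)=0$ otherwise. By the last remark, omitting the higher prime powers is harmless in Gowers norms. For $w\ge2$ put
$$
\Lambda_w(x)=\prod_{p<w}\frac p{p-1}\,1_{p\nmid x},\qquad\text{and let}\qquad z=\exp(L^{1/10}).
$$

\section{Main results}\label{results}

\subsection{Transference for integers and for primes}

The following theorem goes back to Jarn\'{\i}k \cite{Ja}. We quote it from \cite[Lemma 3]{BL}.

\begin{thm}\label{thmA}
There is $\kappa=\kappa(m,n)\ge1$ with the following property. If $\|\Theta^\top\y\|\ge\kappa/Q$ for all $\y\in\Z^n$ with $0<|\y|\le Y$, then $R_\Theta(Q)\le\kappa/Y$.
\end{thm}

Our transference theorem for primes holds for arbitrary lattices.

\begin{theorem}\label{lattice}
There is $C=C(m,n)$ with the following property. If $Q\ge3$ and $\Gamma$ is $(Q,\delta)$-redundant, then every admissible coset of $\Gamma$ contains a point of
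$$
\Pi\big(Q(\log Q)^C,\ \delta(\log Q)^C\big)
$$
whose first $m$ coordinates are primes.
\end{theorem}

The case $\Gamma=\Gamma_\Theta$ is Theorem \ref{main}(a). Combining it with Theorem \ref{thmA} for the matrices $\Theta^{ij}$, and absorbing $\kappa$ into the logarithms, we obtain the direct analogue of Theorem \ref{thmA}.

\begin{corollary}
There is $C=C(m,n)$ with the following property. If $Q\ge3$ and $\|(\Theta^{ij})^\top\y\|\ge1/Q$ for all $i\ne j$ and all $\y\in\Z^n$ with $0<|\y|\le Y$, then
$$
\RP_\Theta\big(Q(\log Q)^C\big)\le(\log Q)^C/Y.
$$
\end{corollary}

\subsection{Linear forms in primes with arbitrary coefficients}

We use the following estimate.

\begin{thm}\label{thmB}
For all $k\ge2$ and $A\ge1$ one has $\|\Lambda-\Lambda_z\|_{U^k}\ll L^{-A}$.
\end{thm}

Leng \cite{Le} proved this bound with $\Lambda_z$ corrected by a term coming from a possible Siegel zero; see also \cite[Proposition 4.6]{MTW}. By \cite[Theorem 2.5]{TT}, the correction has norm $O(q^{-c})$, where $q$ is the exceptional conductor and $c=c(k)>0$. By Siegel's theorem, $q$ exceeds any fixed power of $L$ for large $N$. This gives the form stated above.

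\begin{theorem}\label{gtz}
For $m\ge3$, $d\ge1$ and $A\ge1$ there are $C$ and $N_0$ with the following property. Let $N\ge N_0$, let $\ell_1,\dots,\ell_m$ be $(N,L^{-A})$-nondegenerate on $B$, and let $K$ be a region.
\begin{enumerate}
\item[(a)] For $L^C\le w\le z$,
$$
\sum_{\x\in K\cap\Z^d}\prod_{i=1}^m\Lambda(\ell_i(\x))
=\sum_{\x\in K\cap\Z^d}\prod_{i=1}^m\Lambda_w(\ell_i(\x))+O\big(L^{-A}\,\#B_\Z\big).
$$
\item[(b)] If $B$ is $\exp((\log L)^3)$-thick, then
$$
\sum_{\x\in K\cap\Z^d}\prod_{i=1}^m\Lambda(\ell_i(\x))
=\vol K\prod_p\beta_p+O\big(L^{-A}\vol B\big).
$$
\end{enumerate}
\end{theorem}

This is again a transference statement. The hypothesis concerns only the linear parts, while the conclusion is uniform in the constant terms.

Suppose that the coefficients are bounded and that $B$ is a cube of side comparable to $N$. Then nondegeneracy means that no two of the $\dot\ell_i$ are proportional. In this case part (b) is the Green--Tao--Ziegler theorem with Leng's error term, and the excluded systems are those containing a binary problem such as twin primes.

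\subsection{The loss of two columns}

The number $m-2$ is the exact threshold for Gowers uniform sets.

\begin{theorem}\label{threshold}
Let $n=1$, let $\Theta$ be of Roth type, and let $\sigma>0$.
\begin{enumerate}
\item[(a)] Let $\sigma<m-2$. There is $\tau>0$ such that the following holds for large $N$. If $A_1,\dots,A_m\subset\{1,\dots,N\}$ and $\|1_{A_i}-\frac12\|_{U^{m-1}}\le\tau$ for all $i$, then for every $\eta\in\R$ some $\q\in A_1\times\dots\times A_m$ satisfies $\|\Theta\q-\eta\|\le N^{-\sigma}$.
\item[(b)] Let $\sigma>m-2$ and $k\ge2$. There is $c_0>0$ such that for large $N$ there exist sets $A_i\subset\{1,\dots,N\}$ with $\|1_{A_i}-\frac12\|_{U^k}\le N^{-c_0}$ and $\|\Theta\q\|>N^{-\sigma}$ for all $\q\in A_1\times\dots\times A_m$.
\end{enumerate}
\end{theorem}

\section{Special cases and corollaries}\label{cases}

\subsection{On an inequality of Bugeaud and Laurent}

By \cite{BL}, every shift is uniformly approximable with every exponent below $1/\omega(\Theta^\top)$. The counterpart for primes is as follows.

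\begin{proposition}\label{exponent}
If $\omega=\max_{i\ne j}\omega\big((\Theta^{ij})^\top\big)$ is finite, then $\RP_\Theta(N)\le N^{-1/\omega+o(1)}$.
\end{proposition}

\begin{proof}
Let $\gamma>\omega$. Then $\|(\Theta^{ij})^\top\y\|\gg_{\Theta,\gamma}Y^{-\gamma}$ for $0<|\y|\le Y$. So Theorem \ref{thmA} gives
\begin{equation}\label{Rstar}
R^*_\Theta(Q)\le Q^{-1/\omega+o(1)}.
\end{equation}
Now apply Theorem \ref{main}(a) with $Q=NL^{-C}$.
\end{proof}

For almost every $\Theta$, and for every row of Roth type, one has $\omega=n/(m-2)$. This proves Theorem \ref{typical}.

\subsection{An example: diagonal quadratic forms}

A form in $2m$ integer variables bounded by $t$ takes $O(t^{2m})$ values. So the exponent in the next statement is within $4$ of the best possible one.

\begin{corollary}
Let $(\theta_1,\dots,\theta_m)$ be of Roth type, and let $\varepsilon>0$. For all large $t$ and every $\eta\in\R$ there are integers $|x_i|,|y_i|\le t$ with
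$$
\Big\|\sum_{i=1}^m\theta_i(x_i^2+y_i^2)-\eta\Big\|\le t^{-(2m-4)+\varepsilon}.
$$
\end{corollary}

\begin{proof}
We may assume that $\varepsilon<1$. Put $N'=\lfloor(t^2-1)/4\rfloor$, $N=4N'+1$ and $\Delta=N^{-(m-2)+\varepsilon/4}$. In the variables $(\q,a)\in\R^{m+1}$ consider the forms $\ell_i=4q_i+1$ and the sets
\begin{align*}
B&=\{|\q|\le N',\ |4\Theta\q-a|\le2\Delta\},\\
K&=\{\q\in[0,N']^m,\ |4\Theta\q-a+\theta_1+\dots+\theta_m-\eta|\le\Delta\}.
\end{align*}
The row $4\Theta$ is of Roth type. Apply \eqref{Rstar} and Lemma \ref{geometry} to $\Gamma_{4\Theta}$, with $Q=N^{1-2c}$, $T=N^c$ and a small $c>0$. They show that $B$ is $N^c$-thick and that the forms are $(N,\frac14)$-nondegenerate on $B$.

Here $\beta_2=2^m$, $\beta_p=1$ for $p>2$, and $\vol K\gg\vol B$. By Theorem \ref{gtz}(b), all the numbers $4q_i+1\le t^2$ are prime at some integer point of $K$. Each of these primes is a sum of two squares.
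\end{proof}

\subsection{Linear congruences}

\begin{corollary}
Let $m\ge4$ and let $q$ be a large prime. For all $\mathbf a\in(\Z/q\Z)^m$ outside a set of proportion $O((\log q)^{2-m})$, \emph{every} residue modulo $q$ equals $a_1p_1+\dots+a_mp_m$ with primes $p_i\le q^{1/(m-2)}(\log q)^{C(m)}$.
\end{corollary}

\begin{proof}
Put $\tau=q^{-1/(m-2)}/\log q$. Discard $\mathbf a$ if $\|y\mathbf a^{ij}/q\|\le\tau$ for some $i\ne j$ and some $1\le y<q$. The discarded proportion is $O(q\tau^{m-2})$.

For the remaining $\mathbf a$ we have $\mathbf a^{ij}\ne\mathbf0$, and the lattice $\Z^{m-2}+\Z\mathbf a^{ij}/q$ has no nonzero vector of norm at most $\tau$. Its dual is $\{\x\in\Z^{m-2}:\mathbf a^{ij}\cdot\x\equiv0\}$, which therefore has covering radius $O(1/\tau)$; see \cite[Chapter XI]{Ca2}. Hence $\Gamma=\{\x\in\Z^m:\mathbf a\cdot\x\equiv0\}$ is redundant, with $n=0$ and $Q\ll1/\tau$.

Each coset of $\Gamma$ meets all residue classes modulo any prime $p\ne q$. Modulo $q$, each coordinate vanishes on a proportion $1/q<1/m$ of the coset. So all cosets are admissible, and Theorem \ref{lattice} applies.
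\end{proof}

\section{Some lemmata about lattice points and sieves}\label{lemmata}

\subsection{Lattice points in convex sets}

In this section $K\subset\R^d$ is convex, $K-K\subset B$, and $S=K\cap\Z^d$. Recall that for $0<\tau\le1$ the body $B$ is covered by $O(\tau^{-d})$ translates of $\tau B$. A translate of $\frac12B$ contains at most $\#B_\Z$ integer points, so $\#(2B)_\Z\ll\#B_\Z$.

The first lemma needs no thickness.

\begin{lemma}\label{shift}
If $0<\varepsilon\le1$ and $\vv\in\varepsilon B\cap\Z^d$, then $\#\big(S\mathbin{\triangle}(S+\vv)\big)\ll\varepsilon\,\#B_\Z$.
\end{lemma}

\begin{proof}
Assume that $\vv\ne\mathbf0$ and $\x_0\in S$. Split $\Z^d$ into the progressions $\x+\Z\vv$. A progression which meets $S$ does so in a block of consecutive terms, so it contributes two points to the symmetric difference.

If $\x\in S$, then the points $\x+j\vv$ with $0\le j\le1/\varepsilon$ lie in $\x_0+2B$. Hence at most $\varepsilon\,\#(2B)_\Z$ progressions meet $S$.
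\end{proof}

\begin{lemma}\label{count}
Let $B$ be $T$-thick, and let $u\le T$ be a positive integer. Then every residue class modulo $u$ contains
$$
u^{-d}\big(\vol K+O(uT^{-1}\vol B)\big)
$$
points of $S$. Moreover, $\#B_\Z\ll\vol B$.
\end{lemma}

\begin{proof}
The parallelepiped spanned by $d$ independent integer vectors of $T^{-1}B$ contains a fundamental domain $F$ of $\Z^d$. Thus $F\subset(d/T)B$. Attach the set $\x+uF$ to each point $\x\in S$ of the given class. The union of these disjoint sets differs from $K$ only inside $\partial K+(du/T)B$.

By John's theorem, after a linear map $B$ lies between the Euclidean balls of radii $1$ and $\sqrt d$. Then $K$ is a convex set of bounded diameter, so the $O(u/T)$-neighbourhood of $\partial K$ has volume $O(u/T)$. This proves the first claim. For the second, take $u=1$ and replace $(K,B)$ by $(B,2B)$.
\end{proof}

\begin{lemma}\label{geometry}
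Let $\Gamma$ be $(Q,\delta)$-redundant. Let $T\ge1$, $N\ge4TQ$ and $\Delta\ge T\delta$.
\begin{enumerate}
\item[(a)] For $1\le i<j\le m$, every pair of integers $a,b\in[-N,N]$ occurs as the $i$-th and $j$-th coordinates of a point of $\Gamma\cap\Pi(N,2\Delta)$.
\item[(b)] The box $T^{-1}\Pi(N,2\Delta)$ contains $m+n$ linearly independent points of $\Gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The coset of $a\mathbf e_i+b\mathbf e_j$ contains a point $\mathbf u\in\Pi(Q,\delta)$ with $u_i=u_j=0$. Take $a\mathbf e_i+b\mathbf e_j-\mathbf u$.

(b) The translates of $\Pi'=\Pi(2Q,\delta)$ by $\Gamma$ cover $\R^{m+n}$. Suppose that $\Gamma\cap2\Pi'$ lies in a linear hyperplane $H$. Then $\Pi'+(\Gamma\cap H)$ and $\Pi'+(\Gamma\setminus H)$ are disjoint nonempty closed sets covering $\R^{m+n}$, which is impossible. Finally, $2\Pi'\subset T^{-1}\Pi(N,2\Delta)$.
\end{proof}

\subsection{Correlations of the Cram\'er model}

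The next two lemmata follow the sieve computation of Tao and Ter\"av\"ainen \cite[Section 5]{TT}. We give the proofs because we need uniformity in the coefficients.

\begin{lemma}\label{sieve}
Let $\ell_1,\dots,\ell_r$ be any affine forms with integer coefficients, and let $2\le w_i\le w$. Let $B$ be $T$-thick, and suppose that $s\ge9r+1$ and $w^s\le T$. Then
$$
\sum_{\x\in S}\prod_{i=1}^r\Lambda_{w_i}(\ell_i(\x))
=\big(1+O(e^{-s})\big)\vol K\prod_{p<w}\beta^*_p+O\Big(\frac{w^{2s}(\log w)^r}{T}\vol B\Big),
$$
where $\beta_p^*$ is the local factor of the subsystem $\{\ell_i:w_i>p\}$. The implied constants depend only on $d$ and $r$.
\end{lemma}

\begin{proof}
For $p<w$, let $\Omega_p$ be the set of $\x\bmod p$ at which some form of this subsystem vanishes modulo $p$. Put $g(p)=p^{-d}\#\Omega_p$. The sum equals
$$
W\cdot\#\{\x\in S:\ \x\notin\Omega_p\text{ for all }p<w\},\qquad
W=\prod_i\prod_{p<w_i}\frac p{p-1}\ll(\log w)^r.
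$$
Also, $W\prod_{p<w}(1-g(p))=\prod_{p<w}\beta_p^*$.

If some $g(p)=1$, then the sum and the main term both vanish. Otherwise $g(p)\le\min(r/p,\,1-p^{-d})$ for all $p<w$. So we have a sieve problem of dimension $r$, with constants depending only on $d$ and $r$.

Let $u\le w^s$ be a product of distinct primes below $w$. By Lemma \ref{count}, the number of $\x\in S$ lying in $\Omega_p$ for all $p\mid u$ is
$$
\vol K\prod_{p\mid u}g(p)+O(uT^{-1}\vol B).
$$
The fundamental lemma of the sieve \cite[Lemma 6.8]{FI}, at level $w^s$, evaluates the sifted count as $(1+O(e^{-s}))\vol K\prod_{p<w}(1-g(p))$, up to the sum of these remainders. That sum is $O(w^{2s}T^{-1}\vol B)$.
\end{proof}

\begin{lemma}\label{smallw}
For $2\le w\le z$ one has $\|\Lambda-\Lambda_w\|_{U^k}\ll L^{-A}+w^{-1/2^k}$.
\end{lemma}

\begin{proof}
By Theorem \ref{thmB} it suffices to bound $\|\Lambda_z-\Lambda_w\|_{U^k}$. Expand its $2^k$-th power. We get $N^{-k-1}$ times an alternating sum of correlations as in Lemma \ref{sieve}. The forms are $x+\boldsymbol\omega\cdot\mathbf h$, and each has level $w$ or $z$. The set $K$ consists of the real cubes with vertices in $[1,N]$, and $B=[-2N,2N]^{k+1}$ is $N$-thick.

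These forms are pairwise independent modulo every prime. So by \eqref{beta}, the local factors with $w\le p<z$ have product $1+O(1/w)$. Those with $p<w$ have a product $\mathfrak S\ll1$, which is the same for all the correlations. With $s=\sqrt L$, each correlation equals
$$
\mathfrak S\vol K+O\big(N^{k+1}(w^{-1}+e^{-\sqrt L})\big).
$$
The main terms cancel in the alternating sum.
\end{proof}

\section{A von Neumann inequality for arbitrary coefficients}\label{neumann}

\begin{proposition}\label{vN}
Let $\ell_1,\dots,\ell_m$ be $(N,\rho)$-nondegenerate on $B$, let $K$ be a region, and put $k=m-1\ge2$. Let $f_1,\dots,f_m:\Z\to[-1,1]$ be supported on $[1,N]$. Then for $0<\varepsilon\le1$,
$$
\Big|\sum_{\x\in K\cap\Z^d}\prod_{i=1}^mf_i(\ell_i(\x))\Big|
\ll_{m,d}\#B_\Z\Big(\varepsilon+(\rho\varepsilon^d)^{-k}\min_j\|f_j\|_{U^k}\Big).
$$
\end{proposition}

\begin{proof}
We may assume that the minimum is attained at $j=m$. Put $S=K\cap\Z^d$, and put $F(\x)=\prod_if_i(\ell_i(\x))$ for $\x\in\Z^d$.

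\medskip
\emph{Choice of directions.} Fix $i\le k$. Choose at least $\rho N^2$ points of $B_\Z$ on which $(\dot\ell_i,\dot\ell_m)$ is injective. The form $\dot\ell_i$ takes at most $2N+1$ values on them, and $B$ is covered by $O(\varepsilon^{-d})$ translates of $\frac{\varepsilon}{2k}B$. So $\gg\rho\varepsilon^dN$ of these points lie in one translate and have the same value of $\dot\ell_i$. Subtracting one of them from all of them, we obtain a nonempty set $V_i\subset\frac\varepsilon kB\cap\Z^d$ such that
\begin{equation}\label{directions}
\dot\ell_i=0\text{ on }V_i,\qquad\dot\ell_m\text{ is injective on }V_i,\qquad\#V_i\gg\rho\varepsilon^dN.
\end{equation}

\medskip
\emph{Averaging.} Since $V_1+\dots+V_k\subset\varepsilon B$, Lemma \ref{shift} gives
\begin{equation}\label{average}
\sum_{\x\in S}F(\x)=\sum_{\x\in S}\E_{\vv_1\in V_1,\dots,\vv_k\in V_k}F(\x+\vv_1+\dots+\vv_k)+O(\varepsilon\,\#B_\Z),
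\end{equation}
where $\E$ denotes the average. We bound the inner average for each $\x\in S$ separately.

\medskip
\emph{Passing to a cyclic group.} Fix $\x\in S$ and put $y=\ell_m(\x)\in[1,N]$. Let $M=(2k+2)N$, and let $f$ be the $M$-periodic function which equals $f_m$ on $[1,M]$. It agrees with $f_m$ on $[1-kN,(k+1)N]$.

Regard $D_i=\dot\ell_m(V_i)\subset[-N,N]$ as a subset of $\Z/M\Z$. For $t\in D_i$, let $\vv_i(t)\in V_i$ be its preimage. For $\mathbf t\in(\Z/M\Z)^k$ and $i\le k$ define
$$
b_i(\mathbf t)=f_i\Big(\ell_i\Big(\x+\sum_{l\ne i}\vv_l(t_l)\Big)\Big)\quad\text{if $t_l\in D_l$ for all $l\ne i$},
$$
and $b_i(\mathbf t)=0$ otherwise. Then $|b_i|\le1$, and $b_i$ does not depend on $t_i$. Since $k\ge2$, the product $b_1\cdots b_k$ vanishes outside $D_1\times\dots\times D_k$. By \eqref{directions}, the inner average in \eqref{average} equals
\begin{equation}\label{cyclic}
\frac{M^k}{\#V_1\cdots\#V_k}\ \E_{\mathbf t\in(\Z/M\Z)^k}\,f(y+t_1+\dots+t_k)\prod_{i=1}^kb_i(\mathbf t).
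\end{equation}

\medskip
\emph{Cauchy--Schwarz.} Apply the Cauchy--Schwarz inequality $k$ times. The $i$-th application doubles the variable $t_i$ and removes $b_i$; see \cite[Appendix B]{GT}. It follows that the $2^k$-th power of the average in \eqref{cyclic} is at most
$$
\E_{\mathbf t^{(0)},\mathbf t^{(1)}}\prod_{\boldsymbol\omega\in\{0,1\}^k}f\Big(y+\sum_{i=1}^kt_i^{(\omega_i)}\Big)
=\E_{x,\mathbf h\bmod M}\prod_{\boldsymbol\omega\in\{0,1\}^k}f(x+\boldsymbol\omega\cdot\mathbf h).
$$
Since $M\ge2N$, a cube modulo $M$ with all vertices in $[1,N]$ is a cube in $\Z$. So the right-hand side equals $(N/M)^{k+1}\|f_m\|_{U^k}^{2^k}$.

Thus \eqref{cyclic} is $O\big((\rho\varepsilon^d)^{-k}\|f_m\|_{U^k}\big)$. Insert this in \eqref{average} and use $\#S\le\#B_\Z$.
\end{proof}

\section{Proofs of the main results}\label{proofs}

\subsection{Proof of Theorem \ref{gtz}}

(a) For large $N$, both $\Lambda$ and $\Lambda_w$ take values in $[0,L]$ on $[1,N]$. Replace the factors $\Lambda$ by $\Lambda_w$ one at a time. At each step apply Proposition \ref{vN} to the functions restricted to $[1,N]$ and divided by $L$. With $k=m-1$, the two sums differ by
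$$
\ll L^m\,\#B_\Z\Big(\varepsilon+(L^A\varepsilon^{-d})^k\|\Lambda-\Lambda_w\|_{U^k}\Big).
$$
Take
$$
\varepsilon=L^{-A-m},\qquad E=A+m+k\big(A+d(A+m)\big),\qquad C=2^kE.
$$
For $L^C\le w\le z$, Lemma \ref{smallw} gives $\|\Lambda-\Lambda_w\|_{U^k}\ll L^{-E}$. This proves (a).

(b) Take $w=L^C$, $s=(A+1)\log L$ and $T=\exp((\log L)^3)$. Then $w^{2s}=T^{o(1)}$ and $\prod_{p<w}\beta_p\ll(\log w)^m\ll L$. By part (a) and Lemmata \ref{count} and \ref{sieve}, the sum equals
$$
\vol K\prod_{p<w}\beta_p+O(L^{-A}\vol B).
$$
Suppose that $\dot\ell_i$ and $\dot\ell_j$ are dependent modulo $p$. Then they take $O(N^2/p+N)$ pairs of values on $B_\Z$, so nondegeneracy forces $p\ll L^A$. Hence \eqref{beta} applies to all $p\ge w$, and $\prod_{p\ge w}\beta_p=1+O(1/w)$. Since $w\ge L^{A+1}$, the product may be completed. \qed

\subsection{Proofs of Theorem \ref{lattice} and Theorem \ref{main}}\label{deduction}

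Let $\Gamma$, $T$, $N$ and $\Delta$ be as in Lemma \ref{geometry}, and let $\mathbf u+\Gamma$ be a coset in $G$. Put $d=m+n$, and choose a linear map $\Phi$ of $\R^d$ with $\Phi(\Z^d)=\Gamma$. For $i\le m$, let $\ell_i(\x)$ be the $i$-th coordinate of $\mathbf u+\Phi\x$. These forms have integer coefficients. Put
$$
B=\Phi^{-1}\Pi(N,2\Delta),\qquad K=\big\{\x:\ \mathbf u+\Phi\x\in[1,N]^m\times[-\Delta,\Delta]^n\big\}.
$$
By Lemma \ref{geometry}, the forms are $(N,1)$-nondegenerate on $B$, and $B$ is $T$-thick. The set $K$ is a region, and $\vol K\gg\vol B$.

\begin{proof}[Proof of Theorem \ref{lattice}]
Let the coset be admissible. Then $\beta_p>0$, and hence $\beta_p\ge p^{-d}$, for all $p$. By Lemma \ref{geometry}(a), each map $(\dot\ell_i,\dot\ell_j):\Z^d\to\Z^2$ is onto. So \eqref{beta} holds for all $p$, and $\prod_{p<w}\beta_p\gg1$ uniformly in $w$.

Let $C_1$ be the constant of Theorem \ref{gtz} for $A=1$. Fix $s\ge9m+1$ so large that the factor $1+O(e^{-s})$ in Lemma \ref{sieve} is at least $\frac12$. Take
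$$
T=(\log Q)^{2sC_1+2},\qquad N=\lceil4TQ\rceil,\qquad\Delta=T\delta,\qquad w=L^{C_1}.
$$
As $Q\to\infty$ we have $L\sim\log Q$, and so $w^{2s}(\log w)^m/T\to0$. Theorem \ref{gtz}(a) and Lemmata \ref{count} and \ref{sieve} give
$$
\sum_{\x\in K\cap\Z^d}\prod_{i=1}^m\Lambda(\ell_i(\x))\ge\frac12\vol K\prod_{p<w}\beta_p-o(\vol B),
$$
uniformly in the lattice and the coset. The right-hand side is positive for $Q\ge Q_0(m,n)$. This proves the theorem for such $Q$, with $C=2sC_1+3$.

If $3\le Q<Q_0$, then $\Gamma$ is also $(Q_0,\delta)$-redundant. Since $\log3>1$, this case follows after enlarging $C$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Part (a) is the case $\Gamma=\Gamma_\Theta$ of Theorem \ref{lattice}. For (b), use the construction above with
$$
\Gamma=\Gamma_\Theta,\quad\mathbf u=(\mathbf0,-\et),\quad Q=N^{1-\varepsilon},\quad\delta=R^*_\Theta(Q),\quad T=N^\varepsilon/4.
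$$
Take $\Phi(\q,\mathbf a)=(\q,\Theta\q-\mathbf a)$. Then $\ell_i=q_i$, all $\beta_p$ equal $1$, and $\vol K=(N-1)^m(2\Delta)^n$. Since $\Delta<\frac12$, each $\q$ comes from at most one integer point of $K$. Theorem \ref{gtz}(b) now gives the formula.
\end{proof}

\subsection{Proof of Theorem \ref{threshold}}

(a) Put $\Delta=N^{-\sigma}$. By \eqref{Rstar}, the hypothesis of Theorem \ref{main}(b) holds for a small fixed value of its parameter and all large $N$. Take $B$ and $K$ from the proof of that theorem, and put $S=K\cap\Z^d$. Lemma \ref{count} gives $\#S\gg\#B_\Z$.

Replace the functions $1_{A_i}$ by $\frac12$ one at a time. By Proposition \ref{vN}, for $0<\varepsilon\le1$ the number of solutions is
$$
2^{-m}\#S+O\big((\varepsilon+\varepsilon^{-d(m-1)}\tau)\,\#B_\Z\big).
$$
This is positive if first $\varepsilon$ and then $\tau$ is chosen small enough.

\medskip
(b) Fix $0<\varepsilon<\min(1,\sigma-m+2)$. By Dirichlet's theorem there is an integer $1\le h\le N^{m-2+\varepsilon}$ with
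$$
\|h\theta_l\|\ll N^{-1-\varepsilon/(m-2)}\qquad(3\le l\le m).
$$
Put $\alpha_1=h\theta_1$ and $\alpha_2=-h\theta_2$. Let $c>0$ be small and $N$ large. Every integer vector $\q$ with $|\q|\le N$ and $\|\Theta\q\|\le N^{-\sigma}$ satisfies
\begin{equation}\label{relation}
\|\alpha_1q_1-\alpha_2q_2\|\le N^{-c}.
\end{equation}

Let $i\in\{1,2\}$ and $1\le t\le N^c$. The column $(\theta_i,\theta_3,\dots,\theta_m)^\top$ has exponent $1/(m-1)$, and $m-2+\varepsilon<m-1$. So, for small $c$, its multiple by $th$ is at distance at least $N^{-1+c}$ from $\Z^{m-1}$. For $l\ge3$ we have $\|th\theta_l\|<N^{-1}$. Hence $\|t\alpha_i\|\ge N^{-1+c}$. By the Erd\H os--Tur\'an inequality, the points $\alpha_iq$, $1\le q\le N$, have discrepancy $O(N^{-c}L)$ modulo one.

Cut $\R/\Z$ into $J=\lceil N^{c/2}\rceil$ equal arcs. Let $\chi$ be constant on each arc, with independent uniformly random values $\pm1$. For a cube with vertices $y_{\boldsymbol\omega}\in[1,N]$, the product $\prod_{\boldsymbol\omega}\chi(\alpha_iy_{\boldsymbol\omega})$ has expectation zero unless $\alpha_iy_{\mathbf0}$ shares its arc with some $\alpha_iy_{\boldsymbol\omega}$, $\boldsymbol\omega\ne\mathbf0$. By the discrepancy bound there are $O(N^{k+1}/J)$ such cubes. So we can fix $\chi$ with
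$$
\|\chi(\alpha_1\,\cdot)\|_{U^k}^{2^k}+\|\chi(\alpha_2\,\cdot)\|_{U^k}^{2^k}\ll1/J.
$$

For $i=1,2$, let $A_i$ consist of the $q\in[1,N]$ such that $\chi(\alpha_iq)=(-1)^i$ and $\alpha_iq$ is at distance more than $N^{-c}$ from all endpoints of the arcs. Put $A_3=\dots=A_m=A_1$. Then \eqref{relation} is impossible for $q_1\in A_1$ and $q_2\in A_2$.

Finally, $1_{A_i}(q)-\frac12=\frac12(-1)^i\chi(\alpha_iq)$ for all but $O(JN^{1-c}L)$ values of $q\in[1,N]$. Hence $\|1_{A_i}-\frac12\|_{U^k}^{2^k}\ll N^{-c/2}L$, as required. \qed

\begin{thebibliography}{MTW}

\bibitem[Ba]{Ba} A. Baker, \emph{On some diophantine inequalities involving primes}, J. Reine Angew. Math. 228 (1967), 166--181.

\bibitem[Bi]{Bi} P.-Y. Bienvenu, \emph{A higher-dimensional Siegel--Walfisz theorem}, Acta Arith. 179 (2017), 79--100.

\bibitem[BL]{BL} Y. Bugeaud, M. Laurent, \emph{On exponents of homogeneous and inhomogeneous Diophantine approximation}, Mosc. Math. J. 5 (2005), 747--766.

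\bibitem[Ca1]{Ca1} J.\,W.\,S. Cassels, \emph{An Introduction to Diophantine Approximation}, Cambridge University Press, 1957.

\bibitem[Ca2]{Ca2} J.\,W.\,S. Cassels, \emph{An Introduction to the Geometry of Numbers}, Springer, 1959.

\bibitem[FI]{FI} J. Friedlander, H. Iwaniec, \emph{Opera de Cribro}, AMS Colloquium Publications 57, 2010.

\bibitem[GT]{GT} B. Green, T. Tao, \emph{Linear equations in primes}, Ann. of Math. 171 (2010), 1753--1850.

\bibitem[GT2]{GT2} B. Green, T. Tao, \emph{The M\"obius function is strongly orthogonal to nilsequences}, Ann. of Math. 175 (2012), 541--566.

\bibitem[GTZ]{GTZ} B. Green, T. Tao, T. Ziegler, \emph{An inverse theorem for the Gowers $U^{s+1}[N]$-norm}, Ann. of Math. 176 (2012), 1231--1372.

\bibitem[GrT]{GrT} L. Grimmelt, J. Ter\"av\"ainen, \emph{Random linear configurations in dense sets and primes}, arXiv:2607.28091.

\bibitem[Ja]{Ja} V. Jarn\'{\i}k, \emph{Remarque \`a l'article pr\'ec\'edent de M. Mahler}, \v Casopis P\v est. Mat. Fys. 68 (1939), 103--111.

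\bibitem[KN]{KN} T. Kim, V. Neckrasov, \emph{Twisted Diophantine approximation I: Asymptotic theory; II: Uniform theory}, arXiv:2609.36411, arXiv:2609.36412.

\bibitem[Le]{Le} J. Leng, \emph{Efficient equidistribution of nilsequences}, arXiv:2312.10772.

\bibitem[LSS]{LSS} J. Leng, A. Sah, M. Sawhney, \emph{Quasipolynomial bounds on the inverse theorem for the Gowers $U^{s+1}[N]$-norm}, arXiv:2402.17995.

\bibitem[Ma]{Ma} K. Matom\"aki, \emph{Diophantine approximation by primes}, Glasg. Math. J. 52 (2010), 87--106.

\bibitem[MTW]{MTW} L. Matthiesen, J. Ter\"av\"ainen, M. Wang, \emph{Quantitative asymptotics for polynomial patterns in the primes}, arXiv:2405.12190.

\bibitem[MN]{MN} N. Moshchevitin, V. Neckrasov, \emph{Metric theory of inhomogeneous Diophantine approximations with a fixed matrix}, arXiv:2503.21180.

\bibitem[Sc]{Sc} W.\,M. Schmidt, \emph{Simultaneous approximation to algebraic numbers by rationals}, Acta Math. 125 (1970), 189--201.

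\bibitem[ST]{ST} X. Shao, J. Ter\"av\"ainen, \emph{The Bombieri--Vinogradov theorem for nilsequences}, arXiv:2006.05954.

\bibitem[TT]{TT} T. Tao, J. Ter\"av\"ainen, \emph{Quantitative bounds for Gowers uniformity of the M\"obius and von Mangoldt functions}, arXiv:2107.02158.

\bibitem[Va]{Va} R.\,C. Vaughan, \emph{Diophantine approximation by prime numbers, I}, Proc. London Math. Soc. (3) 28 (1974), 373--384.

\bibitem[Wa]{Wa} A. Walker, \emph{Linear inequalities in primes}, arXiv:1901.04855.

\end{thebibliography}

\end{document}
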